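\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=2pt,topsep=3pt}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}

\newcommand{\C}{\mathbb C}
\newcommand{\bB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\Ae}{\mathcal A_e}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\im}{\operatorname{im}}
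\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Aecodim}{\Ae\text{-}\mathrm{codim}}
\newcommand{\NAe}{N\!\Ae f}
\newcommand{\muI}{\mu_I}
\numberwithin{equation}{section}

\title[A short proof of Mond's conjecture in dimension three]{A short proof of Mond's conjecture \\ for maps from $\mathbb C^3$ to $\mathbb C^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rim\'anyi recently proved Mond's conjecture for corank-one germs $(\mathbb C^3,0)\to(\mathbb C^4,0)$. We give a short proof, which applies to germs and multigerms of any corank. It shows that the image Milnor number exceeds the $\mathcal A_e$-codimension by exactly $\dim_{\mathbb C}(J(g)+(g))/J(g)$, where $g$ is a reduced equation of the image. The new step is a depth estimate for the conductor modulo the Jacobian ideal. It is obtained by mapping the symmetric square of this module onto the ring of the non-immersive locus.
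\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

The inequality $\tau\le\mu$ for an isolated hypersurface singularity has a simple explanation. The Tjurina algebra is a quotient of the Jacobian algebra, and the Jacobian algebra deforms flatly, so that its dimension counts the critical points of a perturbation.

Mond \cite{Mon91} asked for a similar inequality for map germs from $\C^m$ to $\C^{m+1}$. The image of such a germ usually has non-isolated singularities, and its Jacobian algebra is then infinite-dimensional. Fern\'andez de Bobadilla, Nu\~no-Ballesteros and Pe\~nafort Sanchis \cite{FNP} singled out a finite-dimensional submodule, the \emph{Jacobian module}, and showed that the conjecture follows if this module deforms flatly. We prove this flatness directly for $m=3$.

\subsection{Results}

Let $S\subset\C^m$ be a finite set and $f:(\C^m,S)\to(\C^{m+1},0)$ an $\Ae$-finite germ in Mather's nice dimensions. The \emph{image Milnor number} $\muI(f)$ is the $m$-th Betti number of the image of a stable perturbation of $f$. Mond's conjecture asserts that $\Aecodim(f)\le\muI(f)$, and that the two numbers agree for quasihomogeneous $f$. It was settled for $m=1$ in \cite{Mon95} and for $m=2$ in \cite{dJvS91,Mon91}. For $m=3$, Rim\'anyi \cite{Rim26} proved it for monogerms of corank one. His theorem is contained in the following statement.

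\begin{maintheorem}
Let $f:(\C^3,S)\to(\C^4,0)$ be $\Ae$-finite, of any corank. Then
\[
\Aecodim(f)\le\muI(f).
\]
Equality holds whenever $f$ is $\cA$-equivalent to a quasihomogeneous germ.
\end{maintheorem}

To our knowledge the statement is new for higher corank and for multigerms. Examples of corank two were checked in \cite{Alt12}.

The proof in \cite{Rim26} determines the derivations of a quasihomogeneous image from its multiple-point spaces, computes a Hilbert series, and compares the result with Ohmoto's Thom polynomial formula \cite{Ohm16}. It then constructs $\Ae$-finite homogeneous germs of arbitrarily high degree and applies the reduction theorem of \cite{FNP}. None of these steps is needed here.

Instead, we unfold $f$ with one parameter and consider the quotient $N$ of the conductor by the relative Jacobian ideal. It sits in an exact sequence
\[
0\to M\to N\to Q\to0,
\]
where $M$ is the relative Jacobian module and $Q$ is the ring of the non-immersive locus. Flatness of $M$ follows once $N$ has positive depth. Now $N$ has a presentation with three more relations than generators, and for such a module a five-term complex relates $N$ by duality to $\Sym^2N$. Since $Q$ is a \emph{ring}, multiplication maps $\Sym^2N$ onto $Q$. Since $Q$ is Cohen--Macaulay, this gives the required depth.

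The Jacobian module, the sequence above, Lemmas~\ref{lem:length} and~\ref{lem:special}, and the count in \S\ref{sec:count} are due to \cite[\S\S3--6]{FNP}, which builds on \cite{Mon91}. We include proofs of all that we use from there. The five-term complex is the member $\mathcal C^2$ of the Eagon--Northcott family \cite[\S A2.6]{Eis95}. Our contribution is Theorem~A below and its application to $N$. For cyclic modules Theorem~A is a familiar consequence of linkage \cite{PS74}, and dualities between symmetric powers are a known theme in residual intersection theory \cite{EU19}.

Section~\ref{sec:setting} gives the precise statements and Section~\ref{sec:prelim} lists the classical results we quote. Section~\ref{sec:jacobian} sets up the Jacobian module. The depth estimate is proved in Section~\ref{sec:thmA}, and the Main Theorem in Section~\ref{sec:proofB}. Section~\ref{sec:outlook} explains where the dimension enters.

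\section{Setting and main results}\label{sec:setting}

Modules are finitely generated, and $\dim$ without a subscript is Krull dimension. A module over a local ring has \emph{positive depth} if it has no nonzero submodule of finite length. The zero module is allowed throughout.

\begin{theoremA}
Let $R$ be a regular local ring of dimension $5$, and let $N$ be an $R$-module with a presentation $R^{b+3}\to R^b\to N\to0$. Let $Q$ be a finite commutative $R$-algebra and $\pi:N\to Q$ a surjection of $R$-modules. Assume that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\dim Q\le2$ and $\pd_RQ\le3$;
\item $\ker\pi$ and the cokernel of the structure map $R\to Q$ have dimension at most $1$.
\end{enumerate}
Then $N$ has positive depth.
\end{theoremA}

From now on $f:(\C^3,S)\to(\C^4,0)$ is $\Ae$-finite, with image $X$. Write $\cO_S$ for the ring of holomorphic germs on $(\C^3,S)$, and $\cO_T=\C\{y_1,\dots,y_4\}$. We regard $\cO_S$ as an $\cO_T$-algebra through $f^*$. In coordinates,
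\[
\NAe=\cO_S^4\big/\big(df(\cO_S^3)+(f^*\cO_T)^4\big),\qquad\Aecodim(f)=\dim_\C\NAe .
\]
We call $f$ \emph{quasihomogeneous} if it is equivariant for $\C^*$-actions with positive weights on the target and on each branch of the source. Fix a reduced equation $g$ of $X$, let $J(g)$ be its Jacobian ideal, and put
\[
\kappa(g)=\dim_\C\frac{J(g)+(g)}{J(g)} .
\]

Let $F(x,t)=(f_t(x),t)$ be a one-parameter unfolding of $f$. Write $R=\C\{y_1,\dots,y_4,t\}$ for its target ring and $R'$ for its source ring. The image of $F$ has a reduced equation $G\in R$ with $G(y,0)=g(y)$ (see \S\ref{sec:stable}). Put $J_y(G)=(\partial G/\partial y_1,\dots,\partial G/\partial y_4)$. The Jacobian module and its relative version are
\[
M_f=\ker\big(\cO_T/J(g)\to\cO_S/J(g)\cO_S\big),\qquad
M_F=\ker\big(R/J_y(G)\to R'/J_y(G)R'\big).
\]

\begin{theoremB}
For every one-parameter unfolding $F$ of $f$, the $\C\{t\}$-module $M_F$ is free of finite rank $\Aecodim(f)+\kappa(g)$.
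\end{theoremB}

\begin{corollaryC}
$\muI(f)=\Aecodim(f)+\kappa(g)$. In particular, $\muI(f)=\Aecodim(f)$ if and only if $g\in J(g)$.
\end{corollaryC}

\section{Preliminaries and external inputs}\label{sec:prelim}

\subsection{Depth facts}

In this subsection $R$ is any regular local ring, of dimension $d$.

\begin{enumerate}[label=\textup{(D\arabic*)}]
\item\label{D1} \textbf{Auslander--Buchsbaum} \cite[Thm~1.3.3]{BH98}. A nonzero $R$-module of depth $e$ has projective dimension $d-e$.

\item\label{D2} \textbf{Ext and codimension} \cite[Lemma~1.2.4, Thm~1.2.5]{BH98}. Let $c<d$ and let $W$ be an $R$-module with $\dim W\le d-c$. Then $\Ext^i_R(W,R)=0$ for $i<c$, and $\Ext^c_R(W,R)$ has positive depth. Indeed, $W$ is killed by a regular sequence $z=(z_1,\dots,z_c)$, and $\Ext^c_R(W,R)\cong\Hom_R(W,R/(z))$ embeds in a direct sum of copies of $R/(z)$, which has depth $d-c>0$.

\item\label{D3} \textbf{Acyclicity lemma} of Peskine and Szpiro \cite[Exercise~1.4.23]{BH98}, \cite[Lemma~20.11]{Eis95}. Let $0\to C_s\to\dots\to C_0$ be a complex of free $R$-modules. If it is exact at $C_1,\dots,C_s$ after localisation at every prime of height less than $s$, then it is exact at $C_1,\dots,C_s$.

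\item\label{D4} \textbf{Hilbert--Burch} \cite[Thm~20.15]{Eis95}. Let $\psi$ be a $4\times3$ matrix over $R$, and let $\delta_i$ be $(-1)^i$ times the minor omitting row $i$. If $I=(\delta_1,\dots,\delta_4)$ satisfies $\dim R/I\le d-2$, then
$0\to R^3\xrightarrow{\psi}R^4\xrightarrow{\delta}R\to R/I\to0$ is exact.
\end{enumerate}

\subsection{Stable multigerms}\label{sec:stable}

\begin{enumerate}[leftmargin=3em]
\item[(MG)] \textbf{Mather--Gaffney} \cite[Thm~4.5]{MNB20}. The $\Ae$-finite germ $f$ has a finite representative with $f^{-1}(0)=S$ whose multigerm over each point of $X\setminus\{0\}$ is stable.

\item[(St)] \textbf{Classification} \cite[Thm~3.3 and \S4.3]{MNB20}. Up to $\cA$-equivalence, a stable multigerm from $\C^3$ to $\C^4$ is the inclusion of $j\le4$ coordinate hyperplanes, or the cross-cap $(x_1,x_2^2,x_1x_2,x_3)$, or this cross-cap together with the hyperplane $y_4=0$. The images have the weighted homogeneous equations
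\[
y_1\cdots y_j,\qquad y_3^2-y_1^2y_2,\qquad y_4(y_3^2-y_1^2y_2).
\]
\end{enumerate}

In particular, a general point $y$ of any component of $X$ has one preimage, at which $f$ is an immersion. The same then holds for $F$ over $(y,0)$, and near that point the image of $F$ is smooth and transverse to $\{t=0\}$. So $f$ and $F$ are finite and generically one-to-one, and a reduced equation $G$ of the image of $F$ restricts to a reduced equation of $X$. Multiplying $G$ by a unit gives $G(y,0)=g(y)$.

\subsection{Piene's formula}

\begin{enumerate}[leftmargin=3em]
\item[(P)] \cite{Pie79}; see \cite[Lemma~3.1]{FNP} for this form. Let $\phi:(\C^n,S)\to(\C^{n+1},0)$ be finite and generically one-to-one, and let $h$ be a reduced equation of its image. Let $\delta_i$ be $(-1)^i$ times the minor of $d\phi$ omitting row $i$. There is a unique $\lambda\in\cO_{\C^n,S}$ with
\[
(\partial h/\partial y_i)\circ\phi=\lambda\,\delta_i\qquad(1\le i\le n+1),
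\]
and it generates the conductor. In particular $\lambda\,\cO_{\C^n,S}\subseteq\phi^*\cO_{\C^{n+1},0}$.
\end{enumerate}

As $h$ is reduced, $\lambda$ does not vanish identically on any branch, so it is a nonzerodivisor.

\subsection{Siersma's theorem}

The dimensions $(3,4)$ are nice, so $f$ has a \emph{stabilisation}: an unfolding $F$ such that all multigerms of $f_s$ are stable for small $s\ne0$. Put $g_s=G(\cdot,s)$.

\begin{enumerate}[leftmargin=3em]
\item[(Si)] \cite{Sie91,Mon91}; see also \cite[\S2]{FNP}. Let $F$ be a stabilisation, $\bB\subset\C^4$ a sufficiently small ball about $0$, and $s\ne0$ sufficiently small relative to $\bB$. Then
\[
\muI(f)=\sum_{y\in\bB,\ g_s(y)\ne0}\dim_\C\cO_{\C^4,y}/J(g_s).
\]
\end{enumerate}

\section{The conductor and the Jacobian module}\label{sec:jacobian}

Let $\delta_1,\dots,\delta_4\in\cO_S$ be the signed maximal minors of $df$, and $\Delta_1,\dots,\Delta_4\in R'$ those of the $4\times3$ matrix $d_xf_t$. The rings of the non-immersive loci are
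\[
Q_f=\cO_S/(\delta_1,\dots,\delta_4),\qquad Q_F=R'/(\Delta_1,\dots,\Delta_4),
\]
and $Q_F/tQ_F=Q_f$.

\subsection{Local models}

\begin{lemma}\label{lem:local}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $f$ is stable, or $\cA$-equivalent to a quasihomogeneous germ, then $\kappa(g)=0$.
\item For every $\Ae$-finite $f$, the number $\kappa(g)$ is finite, $\dim Q_f\le1$, and $\coker(\cO_T\to Q_f)$ has finite length.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In both cases there are coordinates in which $g=uh$, with $u$ a unit and $h$ weighted homogeneous of degree $e>0$ for positive weights. The Euler field $E$ gives $E(g)=(E(u)+eu)h$. The factor $E(u)+eu$ is a unit because $E$ vanishes at $0$. Hence $g\in J(g)$.

(b) Let $y\ne0$ be close to $0$. If $y\in X$, then $g\in J(g)$ at $y$ by (MG) and (a). If $y\notin X$, then $J(g)$ is the unit ideal at $y$, since the critical points of $g$ near $0$ lie on $X$. Thus $(J(g)+(g))/J(g)$ is supported at the origin.

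By (St), the fibre over $y$ contains at most one non-immersive point, which is a cross-cap. In its normal form the minors generate $(x_1,x_2)$. The quotient is $\C\{x_3\}$, which has dimension one and is a quotient of the target ring. This gives the other two claims.
\end{proof}

It follows that $\dim Q_F\le2$. Applying \ref{D4} on each branch, we get exact sequences
\begin{equation}\label{eq:HB}
\begin{gathered}
0\to\cO_S^3\xrightarrow{\ df\ }\cO_S^4\xrightarrow{\ \delta\ }\cO_S\to Q_f\to0,\\
0\to (R')^3\xrightarrow{d_xf_t}(R')^4\xrightarrow{\ \Delta\ }R'\to Q_F\to0 .
\end{gathered}
\end{equation}

\subsection{The conductor}

Let $\lambda\in\cO_S$ and $\Lambda\in R'$ be given by (P) for $f$ and $F$. The last component of $F$ is $t$, so the first four signed minors of $dF$ are the $\Delta_i$, and $(\partial G/\partial y_i)\circ F=\Lambda\Delta_i$. Uniqueness in (P) gives $\Lambda|_{t=0}=\lambda$. Define the ideals
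\[
\fc_f=(f^*)^{-1}(\lambda\cO_S)\subseteq\cO_T,\qquad\fc_F=(F^*)^{-1}(\Lambda R')\subseteq R,
\]
and on them the maps $\rho_f(h)=(h\circ f)/\lambda$ and $\rho_F(h)=(h\circ F)/\Lambda$. By (P) these maps are onto $\cO_S$ and $R'$, so we have exact sequences
\begin{equation}\label{eq:cond}
0\to\cO_T\xrightarrow{\ g\ }\fc_f\xrightarrow{\ \rho_f\ }\cO_S\to0,\qquad
0\to R\xrightarrow{\ G\ }\fc_F\xrightarrow{\ \rho_F\ }R'\to0 .
\end{equation}
Moreover $\rho_f(\partial g/\partial y_i)=\delta_i$ and $\rho_F(\partial G/\partial y_i)=\Delta_i$. Put
\[
N_f=\fc_f/J(g),\qquad N_F=\fc_F/J_y(G).
\]
Since $J(g)\cO_S=\lambda\cdot(\delta_1,\dots,\delta_4)$, and likewise for $F$, the maps $\rho_f$ and $\rho_F$ induce exact sequences
\begin{equation}\label{eq:MNQ}
0\to M_f\to N_f\to Q_f\to0,\qquad0\to M_F\to N_F\to Q_F\to0 .
\end{equation}

\begin{lemma}\label{lem:length}
$\dim_\C M_f=\Aecodim(f)+\kappa(g)<\infty$.
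\end{lemma}

\begin{proof}
Let $I=\sum\cO_S\delta_i$, so that $M_f=\rho_f^{-1}(I)/J(g)$. By \eqref{eq:cond} there is an exact sequence
\[
0\to\frac{J(g)+(g)}{J(g)}\to M_f\to\frac{I}{\sum\cO_T\delta_i}\to0 .
\]
By \eqref{eq:HB}, $\delta$ identifies $\cO_S^4/df(\cO_S^3)$ with $I$, and it maps $(f^*\cO_T)^4$ onto $\sum\cO_T\delta_i$. So the last term is $\NAe$. Finiteness follows from Lemma~\ref{lem:local}(b).
\end{proof}

\begin{lemma}\label{lem:special}
$M_F/tM_F\cong M_f$.
\end{lemma}

\begin{proof}
As $t$ is a nonzerodivisor on $R'$, the second sequence of \eqref{eq:cond} stays exact modulo $t$. Restriction to $t=0$ maps the resulting sequence to the first one, bijectively on the outer terms. Hence $\fc_F/t\fc_F\cong\fc_f$. This isomorphism takes $\partial G/\partial y_i$ to $\partial g/\partial y_i$, so $N_F/tN_F\cong N_f$, compatibly with the maps to $Q_f$.

The second resolution in \eqref{eq:HB} reduces modulo $t$ to the first. Thus $\Tor_1^{R'}(Q_F,R'/tR')=0$, which means that $t$ is a nonzerodivisor on $Q_F$. So the second sequence of \eqref{eq:MNQ} also stays exact modulo $t$, and $M_F/tM_F\cong\ker(N_f\to Q_f)=M_f$.
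\end{proof}

\section{The symmetric square: proof of Theorem A}\label{sec:thmA}

We use the notation of Theorem~A, and abbreviate $\Ext^i_R(W,R)$ to $\Ext^i(W)$. Write $N=\coker(\varphi:A\to B)$, with $A$ and $B$ free of ranks $b+3$ and $b$. By (i) and (ii), $\dim N\le2$. Thus $\varphi_\fp$ is surjective for every prime $\fp$ of height at most $2$.

\smallskip
\emph{Step 1 (the complex).} Consider the maps
\begin{equation}\label{eq:complex}
0\to B^*\xrightarrow{\ \varphi^*\ }A^*\xrightarrow{\ \varepsilon\ }{\textstyle\bigwedge^2}A\xrightarrow{\ d_2\ }A\otimes B\xrightarrow{\ d_1\ }\Sym^2B\to0,
\end{equation}
where
\[
d_2(a\wedge a')=a\otimes\varphi(a')-a'\otimes\varphi(a),\qquad d_1(a\otimes v)=\varphi(a)\,v .
\]
To define $\varepsilon$, fix a basis $\beta_1,\dots,\beta_b$ of $B^*$ and an identification $\bigwedge^{b+3}A^*=R$. Then $\varepsilon(\alpha)\in\bigwedge^2A=(\bigwedge^2A^*)^*$ is the functional
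\[
\omega\longmapsto\omega\wedge\alpha\wedge\varphi^*\beta_1\wedge\dots\wedge\varphi^*\beta_b .
\]
Note that $\coker d_1=\Sym^2N$.

We claim that \eqref{eq:complex} becomes exact at every prime of height at most $2$. After localising there, we may write $A=Z\oplus B$, with $Z$ free of rank $3$ and $\varphi$ the projection. Then $\varepsilon$ kills $B^*$. It maps $Z^*$ isomorphically onto $\bigwedge^2Z$, because the pairing $\bigwedge^2Z^*\times Z^*\to\bigwedge^3Z^*$ is perfect. Using $\bigwedge^2A=\bigwedge^2Z\oplus(Z\otimes B)\oplus\bigwedge^2B$, we see that \eqref{eq:complex} is the direct sum of the exact pieces
\[
B^*\xrightarrow{\sim}B^*,\qquad Z^*\xrightarrow{\sim}{\textstyle\bigwedge^2}Z,\qquad Z\otimes B\xrightarrow{\sim}Z\otimes B,\qquad
{\textstyle\bigwedge^2}B\hookrightarrow B\otimes B\twoheadrightarrow\Sym^2B .
\]
This proves the claim. The case of the zero prime shows that \eqref{eq:complex} is a complex over the domain $R$.

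\smallskip
\emph{Step 2 (duality).} Put $P=\coker d_2$ and $H=\ker d_1/\im d_2$. By Step~1 and \ref{D3} with $s=3$,
\[
0\to B^*\xrightarrow{\ \varphi^*\ }A^*\to{\textstyle\bigwedge^2}A\to A\otimes B\to P\to0
\]
is a free resolution. Therefore $\Ext^3(P)=\coker\varphi=N$. Step~1 also gives $\dim H\le2$, so $\Ext^2(H)=0$ by \ref{D2}. Now dualise the exact sequences
\[
0\to H\to P\to\im d_1\to0,\qquad0\to\im d_1\to\Sym^2B\to\Sym^2N\to0 .
\]
The second gives $\Ext^3(\im d_1)\cong\Ext^4(\Sym^2N)$. The first then gives an exact sequence
\begin{equation}\label{eq:dual}
0\to\Ext^4(\Sym^2N)\to N\to\Ext^3(H).
\end{equation}
The right-hand term has positive depth, by \ref{D2} with $c=3$.

\smallskip
\emph{Step 3 (multiplication).} Define an $R$-linear map
\[
\sigma:\Sym^2N\to Q,\qquad n\cdot n'\mapsto\pi(n)\pi(n').
\]
It is surjective, because $\pi$ is surjective and $Q$ has a unit element. Let $K=\ker\sigma$. If $\fp$ has height at most $3$, then (ii) shows that $\pi_\fp$ is an isomorphism and that $Q_\fp=R_\fp/\mathfrak a$ for some ideal $\mathfrak a$. So $\sigma_\fp$ is the multiplication map $\Sym^2(R_\fp/\mathfrak a)\to R_\fp/\mathfrak a$, which is bijective. Hence $\dim K\le1$.

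By (i), $\Ext^4(Q)=\Ext^5(Q)=0$, and therefore
\[
\Ext^4(\Sym^2N)\cong\Ext^4(K).
\]
This module has positive depth, by \ref{D2} with $c=4$. Both outer terms of \eqref{eq:dual} thus have positive depth, and so does $N$. \qed

\section{Freeness and Mond's inequality}\label{sec:proofB}

\subsection{Proof of Theorem B}

We apply Theorem~A to the surjection $N_F\to Q_F$ of \eqref{eq:MNQ}.

The ring $R'$ is finite over $R$ and is a product of regular local rings of dimension $4$. It therefore has depth $4$ over $R$, and $\pd_RR'=1$ by \ref{D1}. By \eqref{eq:cond}, $\pd_R\fc_F\le1$. Since $\fc_F$ is a nonzero ideal, it has rank one, and so it has a resolution
\[
0\to R^{b-1}\to R^b\to\fc_F\to0 .
\]
The four generators of $J_y(G)$ add four relations. Hence $N_F$ has a presentation $R^{b+3}\to R^b\to N_F\to0$.

We have seen that $\dim Q_F\le2$. By \eqref{eq:HB}, $\pd_RQ_F\le2+\pd_RR'=3$. This is (i). Modulo $t$, the modules $M_F$ and $\coker(R\to Q_F)$ become $M_f$ and $\coker(\cO_T\to Q_f)$, which have finite length (Lemmas~\ref{lem:local}--\ref{lem:special}). This gives (ii). Thus $N_F$ has positive depth.

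As $M_F/tM_F$ is finite-dimensional, $M_F$ is finite over $\C\{t\}$ by the preparation theorem. The kernel of $t$ on $M_F$ is then a finite-dimensional $R$-submodule of $N_F$, so it is zero. Hence $M_F$ is free over $\C\{t\}$. Its rank is $\dim_\C M_f=\Aecodim(f)+\kappa(g)$. \qed

\subsection{Proof of Corollary C}\label{sec:count}

Let $F$ be a stabilisation. Take a finite representative $F:U\to\bB\times D$, where $\bB$ is a ball and $D$ a disc, and consider the coherent sheaf
\[
\cM=\ker\Big(\cO_{\bB\times D}/J_y(G)\to F_*\big(\cO_U/J_y(G)\cO_U\big)\Big).
\]
Its stalk at the origin is $M_F$, and $M_F/tM_F$ has finite length. After shrinking first $\bB$ and then $D$, the support of $\cM$ is therefore finite over $D$ and meets $\{t=0\}$ at most in the origin. The direct image of $\cM$ on $D$ is coherent, with stalk $M_F$ at $0$. By Theorem~B it is free near $0$, and for small $s\ne0$ we obtain
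\[
\Aecodim(f)+\kappa(g)=\sum_{y\in\bB}\dim_\C\cM_{(y,s)}/(t-s)\cM_{(y,s)} .
\]
If $g_s(y)=0$, the multigerm of $F$ over $(y,s)$ unfolds a stable multigerm of $f_s$. Lemmas~\ref{lem:local}(a), \ref{lem:length} and~\ref{lem:special}, applied to this multigerm, show that the summand is zero. If $g_s(y)\ne0$, then $\cM=\cO_{\bB\times D}/J_y(G)$ near $(y,s)$, and the summand is $\dim_\C\cO_{\C^4,y}/J(g_s)$. By (Si) the sum is $\muI(f)$. \qed

\begin{proof}[Proof of the Main Theorem]
By Corollary~C, $\muI(f)-\Aecodim(f)=\kappa(g)\ge0$. If $f$ is $\cA$-equivalent to a quasihomogeneous germ, then $\kappa(g)=0$ by Lemma~\ref{lem:local}(a).
\end{proof}

\section{What changes for \texorpdfstring{$m>3$}{m>3}?}\label{sec:outlook}

For a germ from $\C^m$ to $\C^{m+1}$, the module $N_F$ has a presentation $R^{b+m}\to R^b$, while the cross-cap locus still has codimension three in the target. The analogue of \eqref{eq:complex} has length $m+1$, ends in $\Sym^{m-1}B$, and can have homology in degrees $0,\dots,m-2$. For $m=3$ the only homology modules are $\Sym^2N$ and $H$, and Section~\ref{sec:thmA} controls both. For $m\ge4$ there are intermediate ones, about which this argument says nothing.

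\end{document}
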